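\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb C}
\def\bZ{\mathbb Z}
\def\cZ{\mathcal Z}
\def\cO{\mathcal O}
\def\ep{\epsilon}
\def\la{\lambda}
\def\Om{\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On Lin's Theorem in the Absence of the Property $IR$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lin proved that almost commuting self-adjoint matrices are uniformly close to commuting ones, and Friis and R\o rdam extended this to $C^*$-algebras with their property $IR$. That property fails in many very regular non-simple $C^*$-algebras. We determine what is actually needed for unital exact $\cZ$-stable $C^*$-algebras: the only obstruction is the Fredholm index relative to a trace. More precisely, the distance from an element $a$ to the normal elements is at most a universal constant times $\|a^*a-aa^*\|^{1/2}+\rho(a)$, where $\rho(a)$ measures the non-zero tracial indices of the elements $a-\la$ and is also a lower bound for the distance. The same method proves Lin's theorem, with the optimal exponent $1/2$, in all $\cO_\infty$-stable $C^*$-algebras, all separable $C^*$-algebras of finite decomposition rank, and all $C^*$-algebras of stable rank one.
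\end{abstract}
\maketitle

\section{\textbf{Definitions and basic results}}

For a $C^*$-algebra $A$, let $N(A)$ be its set of normal elements, and for $a\in A$ put
\[c(a)=\tfrac12(a^*a-aa^*).\]
If $a=X+iY$ with $X$ and $Y$ self-adjoint, then $c(a)=i[X,Y]$. We say that {\it Lin's theorem holds in $A$} if for each $\ep>0$ there is $\delta>0$ such that every contraction $a$ with $\|c(a)\|<\delta$ satisfies $\dist(a,N(A))<\ep$. Lin \cite{L} proved this for the matrix algebras, with $\delta$ independent of the size.

Friis and R\o rdam \cite{FR} proved it for unital algebras with $IR$. This means that the invertibles approximate every element which is not, in any quotient, invertible on exactly one side. Brown \cite[Theorem 2.5]{Br} showed that $IR$ forces invertibles to lift from all quotients, so it is a severe condition on a non-simple algebra. For unital algebras of real rank zero, Kachkovskiy and Safarov \cite{KS} obtained the quantitative bound
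\[\dist(a,N(A))\le C\Big(\|c(a)\|^{1/2}+\sup_{\la\in\bC}\dist(a-\la,GL_0(A))\Big),\]
where $GL_0(A)$ is the identity component of the invertible group. By homogeneity the exponent $1/2$ cannot be changed. Both proofs cut holes in the spectrum, and so both need approximation by invertibles. Yet the coordinate function on the closed disc $\mathbb D$ is normal and is far from the invertibles of $C(\mathbb D)$. We will replace approximation by invertibles with a condition that is necessary.

Let $A$ be unital. For $t\in A$, let $m(t)$ be the minimum of the spectrum of $|t|$. Thus $t$ is left invertible exactly when $m(t)>0$, and $m(t)=m(t^*)$ if $t$ is invertible. A {\it trace} is a lower semicontinuous, additive, positively homogeneous map $\tau:A_+\to[0,\infty]$ with $\tau(x^*x)=\tau(xx^*)$. The positive elements of finite trace generate a closed ideal $I_\tau$, and $\pi_\tau:A\to A/I_\tau$ is the quotient map. We call $t$ {\it $\tau$-Fredholm} if $\pi_\tau(t)$ is invertible. In that case let $g\ge0$ be continuous with compact support in $[0,m(\pi_\tau(t)))$. Then $g(|t|)$ and $g(|t^*|)$ lie in the Pedersen ideal of $I_\tau$ and so have finite trace. The two traces agree when $g(0)=0$, so there is a real number $\ind_\tau(t)$ such that
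\begin{equation}\label{index}
\tau(g(|t|))-\tau(g(|t^*|))=g(0)\ind_\tau(t)
\end{equation}
for all such $g$. This is Breuer's index \cite{Bre}. It is obtained by pairing $\tau$ with the boundary map $K_1(A/I_\tau)\to K_0(I_\tau)$, and it is locally constant on the $\tau$-Fredholm elements. (If $I_\tau=A$, then $\tau$ is bounded and every element has index $0$.) Define the {\it index radius} of $a$ by
\[\rho(a)=\sup\{m(\pi_\tau(a-\la)):\ a-\la\text{ is $\tau$-Fredholm and }\ind_\tau(a-\la)\ne0\}.\]
Here $\tau$ and $\la$ both vary, and the supremum of the empty set is $0$.

\begin{proposition}\label{basic} Let $A$ be a unital $C^*$-algebra.
\begin{itemize}
\item[(i)] $|\rho(a)-\rho(b)|\le\|a-b\|$, and $\rho(a)\le\dist(a,N(A))$.
\item[(ii)] If Lin's theorem holds in $A$, then $\rho$ vanishes identically.
\end{itemize}
\end{proposition}

\begin{proof} (i) If $a-\la$ is $\tau$-Fredholm and $\|a-b\|<m(\pi_\tau(a-\la))$, then the segment from $a-\la$ to $b-\la$ consists of $\tau$-Fredholm elements. So the two indices agree, and $m$ changes by at most $\|a-b\|$. By \eqref{index}, $\rho$ vanishes on $N(A)$.

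(ii) Suppose $\ind_\tau(t)\neq0$. After multiplying $t$ by a positive invertible function of $|t|$, we may assume that $t$ is a contraction and $\pi_\tau(t)$ is unitary. As in \cite[Lemma 2.4]{Br}, let $\{e_i\}$ be a quasi-central approximate identity of $I_\tau$ and put $t_i=t(1-e_i)$. Then $\|c(t_i)\|\to0$, while $\rho(t_i)\ge1$. Now apply (i).
\end{proof}

We write $\precsim$ for Cuntz subequivalence and $d_\tau(h)=\lim_k\tau(h^{1/k})$. We say that $A$ has {\it strict comparison by traces} if, for $h,q\in A_+$ and $\gamma<1$, the inequalities $d_\tau(h)\le\gamma d_\tau(q)$ for all traces $\tau$ imply $h\precsim q$. Let $\cZ$ be the Jiang--Su algebra \cite{JS}. Every exact $\cZ$-stable $C^*$-algebra has strict comparison by traces. Indeed, its Cuntz semigroup is almost unperforated \cite{R2}, almost unperforation amounts to strict comparison by $2$-quasitraces \cite{ERS}, and these are traces by exactness \cite{Haa, BK}.

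Our main theorem is stated here, and its proof occupies \S\S2 and 3.

\begin{theorem}\label{main} There is a universal constant $C$ with the following property. Let $A$ be a unital $\cZ$-stable $C^*$-algebra which is exact or, more generally, has strict comparison by traces. Then for all $a\in A$,
\[\rho(a)\le\dist(a,N(A))\le C\big(\|c(a)\|^{1/2}+\rho(a)\big).\]
\end{theorem}

Thus the tracial index plays the part here that the ordinary index plays in the theorem of Brown, Douglas and Fillmore \cite{BDF} and in its quantitative versions \cite{BD, KS}. Together with Proposition \ref{basic}, the theorem gives:

\begin{corollary} For $A$ as in Theorem \ref{main} the following are equivalent.
\begin{itemize}
\item[(i)] Lin's theorem holds in $A$.
\item[(ii)] For every trace $\tau$, every $\tau$-Fredholm element has index $0$.
\item[(iii)] $\dist(a,N(A))\le C\|c(a)\|^{1/2}$ for all $a\in A$.
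\end{itemize}
\end{corollary}

\begin{corollary}\label{oinf} If $A$ is any $\cO_\infty$-stable $C^*$-algebra, then $\dist(a,N(A))\le2C\|c(a)\|^{1/2}$ for all $a\in A$.
\end{corollary}

\begin{proof} First let $A$ be unital. It is $\cZ$-stable and purely infinite, so $h\precsim q$ whenever $h$ is in the closed ideal generated by $q$ \cite{KR}. Its traces take only the values $0$ and $\infty$, and every closed ideal is the kernel of one of them. So $A$ has strict comparison by traces and $\rho=0$.

In general $A$ is an ideal in the unital algebra $\widetilde A\otimes\cO_\infty$. If $b$ is normal in the larger algebra and $\|a-b\|\le\ep$, apply to $b$ the function $z\mapsto z(1-\ep/|z|)_+$. The result is a normal element of $A$ within $2\ep$ of $a$.
\end{proof}

\begin{example} Let $B$ be unital, simple, exact and $\cZ$-stable, and let $M$ be any compact Hausdorff space. A trace $\tau$ on $C(M)\otimes B$ has $I_\tau=C_0(U)\otimes B$ for some open set $U$. For $0\le f\in C_c(U)$ the trace $\tau(f\,\cdot)$ is bounded, so it agrees on $g(|t|)$ and $g(|t^*|)$. Letting $f$ increase to $1$ on $U$, we see that all indices vanish. So Lin's theorem holds in $C(M)\otimes B$, with a constant independent of $M$ and $B$, although already $C(\mathbb D)\otimes\cZ$ fails $IR$.

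If $\mathcal T$ is the Toeplitz algebra, then $\mathcal T\otimes\cZ$ and $\mathcal T\otimes\cO_\infty$ both fail $IR$, for the same $K$-theoretic reason. Lin's theorem is false in the first and true in the second.
\end{example}

\begin{remark} Instead of cutting holes in the spectrum, we will reduce $\|c(a)\|$ by a fixed factor and then iterate. Where $c(a)$ is near its maximum, $X$ and $Y$ nearly satisfy the canonical commutation relation. We lower $c(a)$ there by a second order effect of a small perturbation. This is modelled on the instability of a constant Yang--Mills field found by Nielsen and Olesen \cite{NO}, and it can also be seen as an infinitesimal form of the hole cutting of \cite{FR}. The Gaussian identities in Lemma \ref{sheet} are approximate forms of classical ones from the Weyl calculus. Averaging devices like the first one in Lemma \ref{prep} appear in \cite{Has, KS}.
\end{remark}

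\section{\textbf{Reducing the self-commutator}}

In this section $a=X+iY$ is an element of an arbitrary unital $C^*$-algebra, $c=c(a)$, and $\|c\|\le1$. For $\la\in\bC$ put $b_\la=a-\la=X_\la+iY_\la$, so that
\begin{equation}\label{bb}
b_\la^*b_\la=X_\la^2+Y_\la^2+c,\qquad b_\la b_\la^*=X_\la^2+Y_\la^2-c.
\end{equation}
In any representation let $\Pi_\la=\chi_{[0,1]}(|b_\la|)$ and $\Pi'_\la=\chi_{[0,1]}(|b_\la^*|)$. These projections vanish for large $|\la|$. Constants implied by $O(\cdot)$ are absolute unless we say otherwise.

\begin{lemma}\label{orth} There is a positive integer $\ell$, independent of $a$, such that with $\Gamma=\ell(\bZ+i\bZ)$,
\[\tfrac12\sum_{\la\in\Gamma}\|v_\la\|^2\le\Big\|\sum_{\la\in\Gamma}v_\la\Big\|^2\le\tfrac32\sum_{\la\in\Gamma}\|v_\la\|^2\]
whenever each $v_\la$ is in the range of $\Pi_\la$. The same holds for $\Pi'_\la$.
\end{lemma}

\begin{proof} We must show that the off-diagonal part $G_0$ of the finite operator matrix $G=(\Pi_\la\Pi_\mu)_{\la,\mu\in\Gamma}$ has norm at most $1/2$. Expanding $(X_\la-X_\mu)^2+(Y_\la-Y_\mu)^2$ and using \eqref{bb}, we get
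\[|\la-\mu|^2\,\Pi_\la\Pi_\mu=\Pi_\la(b_\la^*b_\la+b_\mu^*b_\mu-2c)\Pi_\mu-2\Pi_\la(X_\la X_\mu+Y_\la Y_\mu)\Pi_\mu.\]
The first terms on the right form a matrix of norm at most $4\|G\|$.

We claim that the second term has norm $O(|\la-\mu|^{-1})$. Let $v$ be a unit vector in the range of $\Pi_\la$. Then $\|(X_\la^2+Y_\la^2)v\|\le2$, so $X_\la v$ and $Y_\la v$ are $O(1)$. Commuting $X_\la$ past $Y_\la$ gives
\[2\re\langle X_\la^2v,Y_\la^2v\rangle=\|X_\la Y_\la v\|^2+\|Y_\la X_\la v\|^2+O(1).\]
Hence $X_\la^2v$, $Y_\la^2v$, $X_\la Y_\la v$ and $Y_\la X_\la v$ are all $O(1)$. Now let $w$ be $X_\la v$ or $Y_\la v$, and let $w'$ be a vector of the same kind for $\mu$. Then
\[\re(\mu-\la)\langle w,w'\rangle=\langle X_\la w,w'\rangle-\langle w,X_\mu w'\rangle=O(1),\]
and similarly for $\im(\mu-\la)$. This proves the claim.

The function on $\Gamma$ equal to $|\la|^{-2}$ for $\la\ne0$, and to $0$ at $0$, has $\ell^2$-norm $O(\ell^{-2})$. So its Fourier series has $L^1$-norm $O(\ell^{-2})$, and this bounds the norm of the associated Schur multiplier. Also $\sum_{\la\ne0}|\la|^{-3}=O(\ell^{-3})$. Therefore $\|G_0\|\le O(\ell^{-2})(1+\|G_0\|)+O(\ell^{-3})$, and a large $\ell$ will do. For $\Pi'_\la$, replace $a$ by $a^*$.
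\end{proof}

Fix this $\ell$ and $\Gamma$. By duality,
\begin{equation}\label{bessel}
\sum_{\la\in\Gamma}\|\Pi_\la v\|^2\le\tfrac32\|v\|^2,\qquad\sum_{\la\in\Gamma}\|\Pi'_\la v\|^2\le\tfrac32\|v\|^2.
\end{equation}
Consequently $\|\sum\Pi'_\la y_\la\Pi_\la\|\le\frac32\sup\|y_\la\|$, and likewise for the other three choices of projections.

Given $n\ge1$, divide $\Gamma$ into the sets
\[\Gamma_j=\{\la\in\Gamma:\re\la\equiv j\ell\bmod 2n\ell\},\qquad 1\le j\le2n.\]
Each is invariant under complex conjugation and is a coset of a lattice of covolume $2n\ell^2$. Put $\nu=(\pi/n\ell^2)^{1/2}$. For $0<\kappa\le1$ let $f_\kappa(s)=(1-s/\kappa)_+$. For $z=s+it$ let $w(z)=e^{i(sX+tY)}$, and write $\la\cdot z=\re(\overline\la z)$.

\begin{lemma}\label{sheet} Fix $n$ and $\kappa$. Consider a sequence of elements $a$ with $\|c(a)\|\le1$, in possibly different algebras, and a sequence of vectors $\Om$ of norm at most $1$ in representations of these algebras. Suppose that the functionals $\omega=\langle\,\cdot\,\Om,\Om\rangle$ satisfy
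\[\omega(1-c)\to0\quad\text{and}\quad\|\omega\circ\Ad w(z)-\omega\|\to0\ \text{ locally uniformly in }z.\]
Then, along the sequence,
\begin{itemize}
\item[(i)] $\big(\sum_{\la\in\Gamma}\|\chi_{[0,\kappa]}(|b_\la|)\Om\|^2\big)^{1/2}\le3\kappa+o(1)$;
\item[(ii)] $\big(\sum_{\la\in\Gamma_j}\|f_\kappa(|b_\la^*|)\Om\|^2\big)^{1/2}\ge\nu\|\Om\|-3\kappa-o(1)$ for each $j$.
\end{itemize}
\end{lemma}

\begin{proof} Since $0\le1-c\le2$, the hypotheses give
\begin{equation}\label{top}
\|(1-c)w(z)w(z')\Om\|\to0\quad\text{locally uniformly in }z,z'.
\end{equation}
For families of vectors indexed by $\Gamma$, write $e_\la\equiv e'_\la$ if $\sum_\la\|e_\la-e'_\la\|^2\to0$. Let $g(z)=e^{-|z|^2/4}$. Since $\Gamma\subset\bZ+i\bZ$, Parseval's identity gives
\begin{equation}\label{pars}
\sum_{\la\in\Gamma}\Big\|\int e^{-i\la\cdot z}e(z)\,dz\Big\|^2\le4\pi^2\int_{[0,2\pi]^2}\Big\|\sum_{k\in\bZ+i\bZ}e(z+2\pi k)\Big\|^2dz.
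\end{equation}
So $\int e^{-i\la\cdot z}e(z)\,dz\equiv0$ whenever $e(z)\to0$ locally uniformly and $\|e(z)\|$ is dominated by a fixed multiple of $(1+|z|)g(z)$.

Let $w_\la(z)=e^{-i\la\cdot z}w(z)$ and $\tilde c(z)=2\int_0^1(1-r)w(rz)cw(rz)^*\,dr$. Duhamel's formula gives
\[\partial_sw_\la=i(X_\la-\tfrac t2\tilde c)w_\la,\qquad\partial_tw_\la=i(Y_\la+\tfrac s2\tilde c)w_\la.\]
Hence
\[b_\la w_\la=-2i\,\partial_{\bar z}w_\la-\tfrac i2z\,\tilde c\,w_\la,\qquad b_\la^*w_\la=-2i\,\partial_zw_\la+\tfrac i2\bar z\,\tilde c\,w_\la.\]
By \eqref{top}, $(1-\tilde c(z))w(z)\Om\to0$ locally uniformly. Define
\[P_\la=\frac1{2\pi}\int g\,w_\la\,dz,\quad v_\la=\int\frac{g}{2\pi i\bar z}\,w_\la\Om\,dz,\quad v'_\la=\int\frac{g}{2\pi iz}\,w_\la\Om\,dz.\]
With $\delta_0$ the point mass at $0$, we have the distributional identities
\[(2i\partial_z+\tfrac i2\bar z)g=0,\quad(2i\partial_z+\tfrac i2\bar z)\frac g{2\pi i\bar z}=\delta_0,\quad(2i\partial_{\bar z}-\tfrac i2z)\frac g{2\pi iz}=\delta_0-\frac g{2\pi}.\]
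Integrate by parts and replace $\tilde c$ by $1$. The errors are of the kind described after \eqref{pars}, because the factors $z$ and $\bar z$ cancel the poles. We obtain
\begin{equation}\label{three}
b_\la^*P_\la\Om\equiv0,\qquad\Om\equiv b_\la^*v_\la,\qquad\Om\equiv P_\la\Om+b_\la v'_\la.
\end{equation}
The function $g/2\pi|z|$ has integral $\sqrt\pi$. So by \eqref{bessel} and Minkowski's inequality, the families $(\Pi'_\la v_\la)$ and $(\Pi_\la v'_\la)$ have $\ell^2$-norm less than $3$.

Since $\|\chi_{[0,\kappa]}(|b_\la|)b_\la^*v_\la\|\le\kappa\|\Pi'_\la v_\la\|$, the second relation in \eqref{three} proves (i). Next,
\[\|f_\kappa(|b_\la^*|)b_\la v'_\la\|\le\kappa\|\Pi_\la v'_\la\|,\qquad\|(1-f_\kappa(|b_\la^*|))P_\la\Om\|\le\kappa^{-1}\|b_\la^*P_\la\Om\|.\]
By the other two relations, (ii) will therefore follow from
\begin{equation}\label{mass}
\sum_{\la\in\Gamma_j}\|P_\la\Om\|^2=\nu^2\|\Om\|^2+o(1).
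\end{equation}

To prove this, let $u=w(i\mu)$, where $\mu$ lies in a rectangular fundamental domain $F$ for the lattice underlying $\Gamma_j$. Then $u^*au=a+\mu\bar c$, where $\bar c=\int_0^1w(ir\mu)^*cw(ir\mu)\,dr$. So $u^*w(z)u=\exp i(sX+tY+(\mu\cdot z)\bar c)$. Duhamel's formula and \eqref{top} show that
\[u^*w(z)u\Om-e^{i\mu\cdot z}w(z)\Om\to0\]
locally uniformly. Therefore $P_\la u\Om\equiv uP_{\la-\mu}\Om$, uniformly in $\mu\in F$. By \eqref{pars}, the finite partial sums of $\sum_{\Gamma_j}P_\la^*P_\la$ are bounded in norm by an absolute constant. The approximate invariance of $\omega$ now gives
\[\sum_{\Gamma_j}\|P_\la\Om\|^2=\sum_{\Gamma_j}\|P_\la u\Om\|^2+o(1)=\sum_{\Gamma_j}\|P_{\la-\mu}\Om\|^2+o(1).\]
Average over $\mu\in F$. By Plancherel's theorem $\int_{\bC}\|P_\la\Om\|^2d\la=2\pi\|\Om\|^2$, and $F$ has area $2n\ell^2$. This proves \eqref{mass}.
\end{proof}

The following condition is our substitute for approximation by invertibles. Call $a$ {\it $(n,\kappa,\sigma)$-admissible} if there are positive elements $\theta_1,\dots,\theta_n$, commuting with $a$ and summing to $1$, with this property. Whenever $1\le j\le n$, $\la\in\bC$, and $t$ is $a-\la$ or $(a-\la)^*$, the algebra contains an element $x$ such that
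\begin{equation}\label{adm}
\begin{gathered}
xx^*=\theta_jf_\kappa(|t^*|)^2,\qquad x=x\,\chi_{[0,\kappa]}(|t|),\\
\|t^*x+x^*t\|\le\sigma,\qquad\|xt^*+tx^*\|\le\sigma.
\end{gathered}
\end{equation}
For example, if $t=u|t|$ with $u$ unitary, then $x=iuf_\kappa(|t|)$ satisfies \eqref{adm} with $\theta_j=1$ and $\sigma=0$.

\begin{proposition}\label{step} For each $n$ there are $\kappa,\sigma,\eta\in(0,1)$ with the following property. If $a$ is an $(n,\kappa,\sigma)$-admissible element of a unital $C^*$-algebra $A$ and $\|c(a)\|\le1$, then there is $a'\in A$ with $\|a'-a\|\le1/4$ and $\|c(a')\|\le1-\eta$.
\end{proposition}

\begin{proof} Put $\kappa^2=\nu^2/288n$ and $\gamma=\nu^2/32$. The number $\sigma$ will be chosen last. For $y\in A$ write
\[c(a+y)=c+D(y)+c(y),\qquad D(y)=\tfrac12\big([a^*,y]+[y^*,a]\big).\]

For $\la\in\Gamma_j$ with $j\le n$, let $x_\la$ be given by \eqref{adm} for $t=b_\la$ and $\theta_j$. For $\la\in\Gamma_{n+j}$, let $x_\la$ be the adjoint of the element given by \eqref{adm} for $t=b_\la^*$ and $\theta_j$. In both cases $x_\la$ is a contraction with
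\[x_\la=\chi_{[0,\kappa]}(|b_\la^*|)\,x_\la\,\chi_{[0,\kappa]}(|b_\la|).\]
Let $\xi=\sum_\Gamma x_\la$, which is a finite sum. We have
\[2D(x_\la)=(b_\la^*x_\la+x_\la^*b_\la)-(x_\la b_\la^*+b_\la x_\la^*),\]
and the two terms are supported under $\Pi_\la$ and $\Pi'_\la$ respectively. So $\|\xi\|\le3/2$ and $\|D(\xi)\|\le3\sigma/2$, by the remark after \eqref{bessel}.

We claim that there is a number $K$, depending only on $n$ and not on $\sigma$, such that one can always find $y\in A$ with
\begin{equation}\label{claim}
\|y\|\le K^2,\qquad\|Kc+c(\xi)+D(y)\|\le K-\gamma.
\end{equation}
If not, take a counterexample $(a,\xi)$ for each $K=1,2,\dots$. The Hahn--Banach theorem provides hermitian functionals $\varphi$ of norm one such that
\[K\varphi(c)+\varphi(c(\xi))-K^2\|\varphi\circ D\|\ge K-\gamma.\]
Hence $\varphi(c(\xi))\ge-\gamma$, and as $K\to\infty$ we have $\varphi(c)\to1$ and $\|\varphi\circ D\|\to0$. For self-adjoint $h$,
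\[w(z)^*hw(z)-h=D\Big(-iz\int_0^1w(rz)^*hw(rz)\,dr\Big).\]
So $\|\varphi\circ\Ad w(z)-\varphi\|\to0$ locally uniformly.

Let $\varphi=\varphi_+-\varphi_-$ be the Jordan decomposition. From $\varphi(c)\to1$ we get $\varphi_+(1-c)\to0$ and $\varphi_-(1+c)\to0$. With $e=(1+c)/2$, the Cauchy--Schwarz inequality then gives $\|\varphi_+-\varphi(e\cdot e)\|\to0$. The same argument applies to $\varphi\circ\Ad w(z)$, whose positive part is $\varphi_+\circ\Ad w(z)$. It follows that $\varphi_+$ and $\varphi_-$ are asymptotically invariant too.

Thus Lemma \ref{sheet} applies to the GNS vectors $\Om$ of $\varphi_+$. It also applies to $\Om_j=\theta_j^{1/2}\Om$, since $\theta_j$ commutes with $a$. Note that $\sum_j\|\Om_j\|^2=\|\varphi_+\|$. By Lemma \ref{orth} and Lemma \ref{sheet}(i),
\[\varphi_+(\xi^*\xi)\le\tfrac32\sum_\Gamma\|x_\la\Om\|^2\le\tfrac{27}2\kappa^2+o(1).\]
By Lemma \ref{orth}, Lemma \ref{sheet}(ii), and the inequality $(p-q)_+^2\ge p^2/2-q^2$,
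\[\varphi_+(\xi\xi^*)\ge\tfrac12\sum_{j=1}^n\sum_{\la\in\Gamma_j}\|f_\kappa(|b_\la^*|)\Om_j\|^2\ge\tfrac14\nu^2\|\varphi_+\|-\tfrac92n\kappa^2-o(1).\]
Hence $\varphi_+(c(\xi))\le-\nu^2\|\varphi_+\|/8+9n\kappa^2+o(1)$. The same argument for $a^*$, $\xi^*$ and the sets $\Gamma_{n+j}$ gives $-\varphi_-(c(\xi))\le-\nu^2\|\varphi_-\|/8+9n\kappa^2+o(1)$. Adding, we find
\[\varphi(c(\xi))\le-\nu^2/16+o(1)=-2\gamma+o(1).\]
This contradiction proves the claim.

Take $y$ as in \eqref{claim}, let $0<\ep<K^{-1/2}$, and put $a'=a+\ep\xi+\ep^2y$. Then
\[c(a')=(1-K\ep^2)c+\ep^2\big(Kc+c(\xi)+D(y)\big)+\ep D(\xi)+O_K(\ep^3).\]
So $\|c(a')\|\le1-\gamma\ep^2+3\ep\sigma/2+O_K(\ep^3)$. Choose $\ep$ so small that $\|a'-a\|\le1/4$ and the last term is at most $\gamma\ep^2/4$. Then take $\sigma=\gamma\ep/6$ and $\eta=\gamma\ep^2/2$.
\end{proof}

\section{\textbf{$\cZ$-stability and the index}}

Following \cite{Br}, an element is {\it $\delta$-almost regular} if it is invertible in every quotient where it, or its adjoint, is bounded below by $\delta$. By \cite[Proposition 1.1]{Br} this is automatic for $a-\la$ when $\delta$ is a large multiple of $\|c(a)\|^{1/2}$. We need it for much smaller $\delta$, together with the vanishing of indices. The next lemma achieves both at almost no cost in $\|c(a)\|$.

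We will use that $\cZ\cong\cZ^{\otimes\infty}$ is simple and nuclear \cite{JS}, that it has strict comparison, and that it contains a self-adjoint element with spectrum $[0,1]$ whose distribution for the unique tracial state is Lebesgue measure \cite{R2}.

\begin{lemma}\label{prep} For $\delta,\eta\in(0,1)$ there is a constant $K_1$ with the following property. Let $A=A_0\otimes\cZ\otimes\cZ$ be unital, and let $a\in A_0$ satisfy $\|c(a)\|\le1-\eta/2$ and $\rho(a)\le1$, with $\rho$ computed in $A$. Then there is $b\in A_0\otimes\cZ\otimes1$ such that $\|b-a\|\le K_1$, $\|c(b)\|\le1$, and
\begin{itemize}
\item[$(*)$] for all $\tau$ and $\la$, if $m(\pi_\tau(b-\la))\ge\delta$ or $m(\pi_\tau(b-\la)^*)\ge\delta$, then $b-\la$ is $\tau$-Fredholm of index $0$.
\end{itemize}
\end{lemma}

\begin{proof} Write $a=X+iY$, and let $X'$ be the average of $e^{isY}Xe^{-isY}$ over a standard Gaussian variable $s$. Then $c'=i[X',Y]$ is the corresponding average of $c(a)$. So $\|X'-X\|\le1$, $\|c'\|\le1-\eta/2$, and, on integrating by parts, $\|[Y,c']\|\le1$.

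Fix a smooth real function $\psi$ such that $\psi=0$ on $[-1,1]$, $|\psi'|\le1+\eta/4$, and $\psi(y)-y$ is periodic. For a large number $\Lambda$, to be chosen, put
\[\psi_r(y)=r+\Lambda\psi((y-r)/\Lambda).\]
This depends periodically on $r$, and $\psi_r=r$ on $[r-\Lambda,r+\Lambda]$. We have
\[i[X',e^{iuY}]=iu\int_0^1e^{isuY}c'e^{i(1-s)uY}ds=iue^{iuY}c'+O(u^2).\]
Summing the Fourier series of $\psi(y)-y$, we obtain
\[i[X',\psi_r(Y)]=\psi_r'(Y)c'+O_\psi(1/\Lambda).\]
So $\|c(X'+i\psi_r(Y))\|\le1$ for all $r$ if $\Lambda$ is large.

Let $a_p$, $0\le p\le1$, be the following path in $A_0$. It runs linearly from $a$ to $X'+iY$, then linearly to $X'+i\psi_0(Y)$, and then through the elements $X'+i\psi_r(Y)$ as $r$ covers one period. Since $c$ is linear in each of the real and imaginary parts, $\|c(a_p)\|\le1$ throughout. Let $Q=[0,1]\times[-8,8]$, embed $C(Q)$ unitally in the first copy of $\cZ$, and define $b\in A_0\otimes C(Q)$ by
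\[b(p,s)=a_p+s.\]
Then $\|c(b)\|\le1$, and $\|b-a\|$ is bounded in terms of $\psi$ and $\Lambda$.

Let $\la=x+iy$. Suppose that in some representation of $A_0$ there is a unit vector $v$ with $\|(a-\la)v\|<2$ or $\|(a-\la)^*v\|<2$. We claim that, if $\Lambda$ is large enough in terms of $\delta$, there are $(p,s)\in Q$ and a vector $w$ with
\begin{equation}\label{flat}
\|(b(p,s)-\la)w\|<\delta\|w\|,\qquad\|(b(p,s)-\la)^*w\|<\delta\|w\|.
\end{equation}
By \eqref{bb}, $\|(Y-y)v\|\le3$ and $\|(X'-x)v\|\le4$. So the spectral measure of $X'$ at $v$ gives mass at least $3/4$ to $[x-8,x+8]$. Fix a smooth function $0\le k\le1$ which is $1$ on $[-1/2,1/2]$ and is supported in $[-1,1]$. For some $x'\in[x-8,x+8]$, the norm of $v_1=k(2(X'-x')/\delta)v$ is bounded below in terms of $\delta$ alone. Since $\|[X',Y]\|\le1$, we have $\|(Y-y)v_1\|=O_\delta(1)$. Thus $w=k((Y-y)/\Lambda)v_1$ satisfies
\[\|w-v_1\|=O_\delta(1/\Lambda),\qquad\|(X'-x')w\|\le\tfrac\delta2\|v_1\|+O(1/\Lambda),\qquad\psi_y(Y)w=yw.\]
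Choose $p$ with $a_p=X'+i\psi_y(Y)$, and put $s=x-x'$. Both $b(p,s)-\la$ and its adjoint send $w$ to $(X'-x')w$, and \eqref{flat} follows for large $\Lambda$.

Now let $\tau$ be a trace on $A$ with $I_\tau\ne A$. Then $I_\tau=J\otimes\cZ\otimes\cZ$ for an ideal $J$ of $A_0$, and $(A_0/J)\otimes C(Q)$ embeds in $A/I_\tau$. Suppose $m(\pi_\tau(b-\la))\ge\delta$; the other case is the same. Then every $b(p,s)-\la$ is bounded below by $\delta$ modulo $J$. By the claim, applied to a faithful representation of $A_0/J$, both $\pi_\tau(a-\la)$ and its adjoint are bounded below by $2$. Since $\rho(a)\le1$, the element $a-\la$ is $\tau$-Fredholm of index $0$.

Contracting $Q$ to $(0,0)$ gives a path from $b-\la$ to $a-\la$ whose image under $\pi_\tau$ consists of left invertibles. The invertibles are open and closed among the left invertibles. So the path consists of $\tau$-Fredholm elements, and $\ind_\tau(b-\la)=0$.
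\end{proof}

The $K$-theory class of the index of $b-\la$ may still be non-zero, so a unitary polar decomposition need not exist. Admissibility asks for less: the approximate cokernel may be treated one piece at a time.

\begin{lemma}\label{pieces} Let $A=A_1\otimes\cZ$ be unital with strict comparison by traces, and let $0<\delta\le\kappa\le1$. If $b\in A_1$ satisfies $(*)$, then $b$ is $(3,\kappa,2\delta)$-admissible in $A$.
\end{lemma}

\begin{proof} Let $t$ be $b-\la$ or $(b-\la)^*$, and put $h=(\delta-|t^*|)_+$ and $q=(\delta-|t|)_+$. We first show that $d_\tau(h)=d_\tau(q)$ for each trace $\tau$ on $A$. If either number is finite, then $h$ or $q$ lies in $I_\tau$. By $(*)$, $t$ is then $\tau$-Fredholm of index $0$, with $m(\pi_\tau(t))\ge\delta$. Now let $g$ increase to $\chi_{[0,\delta)}$ in \eqref{index}.

Using the element of $\cZ$ with Lebesgue distribution, choose positive contractions $\theta_j,\tilde\theta_j,\theta'_j\in\cZ$, for $j=1,2,3$, such that
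\[\theta_1+\theta_2+\theta_3=1,\qquad\tilde\theta_j\theta_j=\theta_j,\qquad\tilde\theta_j\theta'_j=0.\]
We can arrange that the open support of $\tilde\theta_j$ has measure less than $2/5$ and that of $\theta'_j$ has measure more than $3/5$. In the Cuntz semigroup of $\cZ$ we then have $5[\tilde\theta_j]\le2[1]$ and $3[1]\le5[\theta'_j]$. Hence $d_\tau(h\otimes\tilde\theta_j)\le\frac23d_\tau(q\otimes\theta'_j)$ for all $\tau$, and so
\[h\otimes\tilde\theta_j\precsim q\otimes\theta'_j.\]
Let $0\le g\le1$ be continuous, equal to $0$ near $0$ and to $1$ on $[\delta/2,\infty)$. By \cite[Proposition 2.4]{R1} and functional calculus, there is $r$ in the closed left ideal generated by $q\otimes\theta'_j$ with $rr^*=g(h\otimes\tilde\theta_j)$.

Write $f_\kappa^2=f_0^2+f_1^2$, where $f_0,f_1\ge0$ are continuous, $f_0$ is supported in $[0,\delta/2]$, and $f_1(0)=0$. Let $t=v|t|$ be the polar decomposition in $A_1^{**}$, and define elements of $A$ by
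\[\alpha=ivf_1(|t|)\otimes\theta_j^{1/2},\qquad\beta=\big(f_0(|t^*|)\otimes\theta_j^{1/2}\big)r,\qquad x=\alpha+\beta.\]
Then $\alpha\beta^*=0$, because $\theta_j\theta'_j=0$. Also $\alpha\alpha^*=f_1(|t^*|)^2\otimes\theta_j$ and $\beta\beta^*=f_0(|t^*|)^2\otimes\theta_j$. So $xx^*=f_\kappa(|t^*|)^2\otimes\theta_j$, and clearly $x=x\chi_{[0,\kappa]}(|t|)$. Finally,
\[t^*\alpha+\alpha^*t=\alpha t^*+t\alpha^*=0,\qquad\|t^*\beta\|\le\delta,\qquad\|\beta t^*\|\le\delta.\]
Thus \eqref{adm} holds with $\sigma=2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] The lower bound is Proposition \ref{basic}(i). For the upper bound, take $\kappa,\sigma,\eta$ from Proposition \ref{step} with $n=3$. Let $\delta=\min(\kappa,\sigma/2,1/4)$, and take $K_1$ from Lemma \ref{prep}. Put
\[S(a)=\max\big(\|c(a)\|/(1-\eta/2),\ \rho(a)^2\big).\]
This function is continuous, and $S(sa)=s^2S(a)$ for $s>0$.

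Suppose $S(a)<1$. Since $A\cong A\otimes\cZ^{\otimes\infty}$, we can write $A=A_0\otimes\cZ\otimes\cZ$ and find $a_0\in A_0$ with $\|a-a_0\|<1/4$ and $S(a_0)<1$. Apply Lemma \ref{prep} to $a_0$ to obtain $b$. By Lemma \ref{pieces} and Proposition \ref{step}, there is $a'$ with $\|a'-b\|\le1/4$ and $\|c(a')\|\le1-\eta$. Condition $(*)$ gives $\rho(b)\le\delta$, so $\rho(a')\le1/2$. Thus
\[\|a'-a\|\le K_1+1/2,\qquad S(a')\le\vartheta:=\max\Big(\frac{1-\eta}{1-\eta/2},\frac14\Big)<1.\]

Now let $a$ be arbitrary, and let $s>S(a)^{1/2}$. Fix $\vartheta_1$ with $\vartheta^{1/2}<\vartheta_1<1$. Rescaling and iterating, we obtain elements $a_1=a,a_2,\dots$ of $A$ with
\[S(a_{k+1})^{1/2}<\vartheta_1^ks,\qquad\|a_{k+1}-a_k\|\le(K_1+1/2)\vartheta_1^{k-1}s.\]
They converge to a normal element within $(K_1+1/2)s/(1-\vartheta_1)$ of $a$. None of the constants depends on $A$.
\end{proof}

\section{\textbf{Additional results and questions}}

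Proposition \ref{step} also applies to algebras that are not $\cZ$-stable.

\begin{theorem}\label{other} Let $A$ be a $C^*$-algebra.
\begin{itemize}
\item[(i)] If $A$ has stable rank one, then $\dist(a,N(A))\le C_0\|c(a)\|^{1/2}$ for all $a\in A$, where $C_0$ is universal.
\item[(ii)] If $A$ is separable and has decomposition rank at most $d<\infty$, then the same estimate holds with a constant depending only on $d$.
\end{itemize}
\end{theorem}

\begin{proof} Both hypotheses pass to $\widetilde A$, and subtracting the scalar part of a normal approximant at most doubles the error. So we may assume that $A$ is unital. Let $A_\infty=\prod_kA/\bigoplus_kA$.

It suffices to show that each $a\in A$ is $(n,\kappa,0)$-admissible in $A_\infty$ for all $\kappa$, with $n=1$ in (i) and $n=d+1$ in (ii). Indeed, suppose $\|c(a)\|\le1$, apply Proposition \ref{step} in $A_\infty$, and take a late term of a sequence representing the result. This gives $a'\in A$ with $\|a'-a\|<1/2$ and $\|c(a')\|<1-\eta/2$. We can then rescale and iterate as above.

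(i) Each $t\in A$ is a limit of invertibles, so $t=u|t|$ with $u$ unitary in $A_\infty$. Use the example after \eqref{adm}.

(ii) By \cite[Proposition 5.1]{KW}, the completely positive approximations defining decomposition rank can be chosen so that the maps into the finite-dimensional algebras $F_k$ are asymptotically multiplicative. Let $F=\prod F_k/\bigoplus F_k$. We obtain a $*$-homomorphism $\Psi:A\to F$ and completely positive contractive order zero maps $\Phi_1,\dots,\Phi_n:F\to A_\infty$ with $\sum_j\Phi_j\Psi(t)=t$ for $t\in A$. After cutting down the $F_k$ by projections, we may assume that $\Psi$ is unital.

Put $\theta_j=\Phi_j(1)$, so that $\sum\theta_j=1$. By \cite{WZ}, $\Phi_j=\theta_j\pi_j$, where $\pi_j:F\to A_\infty^{**}$ is a $*$-homomorphism whose range commutes with $\theta_j$. Moreover $\theta_j^{1/2}\pi_j(F)\subset A_\infty$. Let $u\in A$ be unitary and put $u_j=\pi_j\Psi(u)$. Since $\sum\theta_j^{1/2}u_j\theta_j^{1/2}=u$, expansion gives
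\[\sum_j|u_j\theta_j^{1/2}-\theta_j^{1/2}u|^2\le1-2+1=0.\]
By linearity and by taking adjoints,
\[\theta_j^{1/2}\pi_j\Psi(t)=\theta_j^{1/2}t=t\theta_j^{1/2}\qquad(t\in A).\]
In $F$ we can write $\Psi(t)=v|\Psi(t)|$ with $v$ unitary. Then
\[x=\theta_j^{1/2}\pi_j\big(ivf_\kappa(|\Psi(t)|)\big)\]
has $xx^*=\theta_jf_\kappa(|t^*|)^2$, $x^*x=\theta_jf_\kappa(|t|)^2$, and $t^*x+x^*t=xt^*+tx^*=0$. This is \eqref{adm} with $\sigma=0$.
\end{proof}

The qualitative form of (i) is due to Friis and R\o rdam \cite{FR}, and the estimate in the presence of real rank zero is the subject of \cite{KS}. By \cite[Theorem 4.2]{Br}, part (i) covers every algebra with $IR$ that has no purely infinite simple subquotient. In (ii), and in Theorem \ref{main} and Corollary \ref{oinf}, neither $IR$ nor real rank zero need hold.

The arguments above do not settle the following questions.
\begin{itemize}
\item[1] Does the estimate of Theorem \ref{other}(i) hold in every $C^*$-algebra with $IR$?\\
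\item[2] Does Theorem \ref{main} hold for unital $C^*$-algebras of finite nuclear dimension, with a constant depending on the dimension?\\
\item[3] Does it hold for all unital $\cZ$-stable $C^*$-algebras, if $\rho$ is defined by means of $2$-quasitraces?
\end{itemize}

For the first question, the missing step is a version of Lemma \ref{prep} that does not use a central copy of $C(Q)$. The second would also require a version of Lemma \ref{pieces} without a tensor factor $\cZ$.

\end{document}
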